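\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{hyperref,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}

\numberwithin{equation}{theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
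\newcommand{\frakC}{\mathfrak{C}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\frakr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\TV}{TV}

\begin{document}
\title{Turaev--Viro invariants and Hilbert class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calA$ be a spherical fusion category over $\CC$. We show that the Turaev--Viro invariant attached by $\calA$ to a closed $3$-manifold need not be a cyclotomic number. For one of the near-group categories constructed by Radchenko and Wheeler, these invariants generate a field containing the Hilbert class field of $\QQ(\sqrt{11877})$, which is nonabelian over $\QQ$. The argument uses Ocneanu rigidity to recover the category from the invariants of closed manifolds, extracts from the category a product of Stark--Shintani class invariants, and computes the Galois action on this product by comparison with elliptic units. It also shows that neither this category, nor any Morita equivalent one, nor its Drinfeld center has a form over a cyclotomic field, even if the form is not required to be split. This answers in the negative the unrestricted version of a question of Etingof--Nikshych--Ostrik.
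\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Overview}

Let $\calA$ be a spherical fusion category over $\CC$. The state sum of Turaev--Viro \cite{turaev-viro} and Barrett--Westbury \cite{barrett-westbury} attaches to each closed oriented $3$-manifold $M$ an algebraic number $\TV_\calA(M)$. This is also the Reshetikhin--Turaev invariant of $M$ for the Drinfeld center $\calZ(\calA)$, which is a modular category.

In the standard examples, which come from finite groups or from quantum groups at roots of unity, these numbers lie in cyclotomic fields. For every $\calA$, the modular data of $\calZ(\calA)$ are cyclotomic \cite[\S 8.14, \S 8.18]{egno}, and hence so is any invariant that can be computed from them, such as that of a lens space. The question is whether $\TV_\calA(M)$ is cyclotomic for all $\calA$ and $M$. We show that it is not; see Corollary~\ref{C:main} for the proof.

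\begin{theorem} \label{T:invariants}
Let $H$ be the Hilbert class field of $\QQ(\sqrt{11877})$; it is a nonabelian Galois extension of $\QQ$ of degree $8$. There exists a spherical fusion category $\calA$ such that the field generated by the numbers $\TV_\calA(M)$, for $M$ a closed oriented $3$-manifold, contains $H$. In particular, there exists such an $M$, which may be taken to be hyperbolic, for which $\TV_\calA(M)$ lies in no cyclotomic field.
\end{theorem}

This bears on a question of Etingof--Nikshych--Ostrik \cite[\S 2]{eno}, who asked whether every fusion category is defined over a cyclotomic field. The answer depends \emph{a priori} on whether one asks for a \emph{split} form, in which every simple object is individually defined over the smaller field, or for an arbitrary form (Definition~\ref{D:form}). For split forms the answer is known to be negative, as we recall below. As far as we know, the question for arbitrary forms has remained open. We answer it, even allowing for a Morita equivalence; see again Corollary~\ref{C:main} for the proof.

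\begin{theorem} \label{T:forms}
For the same $\calA$ and $H$, let $k$ be a subfield of $\CC$ over which either some fusion category Morita equivalent to $\calA$, or the braided category $\calZ(\calA)$, has a form (split or not). Then $k$ contains $H$.
\end{theorem}

We spend the rest of the introduction describing earlier work and outlining the proof.

\subsection{Prior results: split forms}

Morrison and Snyder \cite{morrison-snyder} showed that certain fusion categories coming from the Haagerup and extended Haagerup subfactors have no split cyclotomic form. Davidovich, Hagge, and Wang \cite{dhw} then conjectured that modular categories do have such forms. That conjecture was recently disproved by Gannon, Schopieray, and Yadav \cite[Theorem~7.2]{gsy}, using the center of a Haagerup--Izumi category for $\ZZ/5\ZZ$. Their theorem is the closest precedent for ours.

An obstruction to split forms does not by itself imply either of our theorems. A field automorphism $\sigma$ may carry a category to an equivalent one, in such a way that every equivalence permutes the simple objects nontrivially. This rules out a split form over the fixed field of $\sigma$, yet $\sigma$ fixes the invariant of every closed manifold. What we need is an automorphism which fixes all roots of unity and changes the Morita equivalence class itself.

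\subsection{Prior results: quantum dilogarithms}

A \emph{near-group category} is a fusion category with exactly one noninvertible simple object. Izumi \cite{izumi} reduced the construction of an important class of these to a system of polynomial equations, and Evans--Gannon \cite{evans-gannon} solved the system for some small groups. Radchenko and Wheeler \cite{rw} discovered that special values of Faddeev's modular quantum dilogarithm at real quadratic points give infinitely many solutions; see \cite{gsy, huang} for related constructions. Up to roots of unity, these values are the class invariants of Stark and Shintani (see also \cite{kopp}). It is proved in \cite{rw} that they are algebraic, but the Galois action on them predicted by Stark's conjecture is not determined there.

\subsection{From closed manifolds to class fields}

After the background in \S\ref{sec:background}, the proof has three steps.

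In \S\ref{sec:closed}, we show under a mild hypothesis that the invariants of closed manifolds determine $\calZ(\calA)$. An interpolation argument recovers the invariants of colored links. These include all polynomial gauge invariants of the associator and braiding, which separate categories because of Ocneanu rigidity.

In \S\ref{sec:near-group}, we consider near-group categories whose group has prime order $p \equiv 3 \pmod 4$. For those of Izumi's form, we show that Morita equivalence implies equivalence. We also attach to each one an element $u$ of $\QQ \otimes \Qbar^\times$, well defined up to sign, by multiplying together certain $6j$-symbols with exponents given by the Legendre symbol.

In \S\ref{sec:class fields}, we compute $u$ for a category of Radchenko and Wheeler. Its logarithm is a sum of derivatives of Hecke $L$-functions of $K = \QQ(\sqrt{p(p+4)})$, one for each character of the class group. If the class group is killed by $4$, each of these is also an $L$-function of an imaginary quadratic field, where Stark's conjecture is a theorem. The use of such coincidences goes back to Shintani \cite{shintani}. It follows that any automorphism over $K$ which preserves $\pm u$ fixes the Hilbert class field. For $p = 107$ the class group is cyclic of order $4$, which is small enough for this argument and large enough to give a nonabelian field.

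We assemble these steps in \S\ref{sec:corollaries}. The manifold in Theorem~\ref{T:invariants} is shown to exist but is not exhibited, and we make no claim that the category is unitary.

\section{Background on fusion categories}
\label{sec:background}

\subsection{Conjugates and forms}

\begin{notation}
Let $\Qbar$ be the algebraic closure of $\QQ$ in $\CC$. All fusion categories are over $\CC$, with terminology as in \cite{egno}. For simple objects $a,b,c$, put $V_{ab}^c := \Hom(c, a \otimes b)$. In a pivotal category, write $d_a$ for the dimension of $a$. All $3$-manifolds are closed, connected, and oriented. All links are framed oriented links in $S^3$.
\end{notation}

\begin{defn} \label{D:form}
For $\sigma \in \Aut(\CC)$, the \emph{conjugate} $\calA^\sigma$ of a fusion category $\calA$ is obtained by applying $\sigma$ to all structure constants. Spherical structures and braidings are carried along, and
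\[
\calZ(\calA^\sigma) = \calZ(\calA)^\sigma, \qquad \TV_{\calA^\sigma}(M) = \sigma(\TV_\calA(M)).
\]
A \emph{form} of $\calA$ over a subfield $k$ of $\CC$ is a $k$-linear monoidal category which becomes equivalent to $\calA$ after extending scalars to $\CC$ and splitting idempotents. Forms of braided categories are defined similarly. If $\calA$ has a form over $k$, then $\calA^\sigma \simeq \calA$ for all $\sigma \in \Aut(\CC/k)$.
\end{defn}

\begin{lemma} \label{L:standard}
Let $\calA, \calA'$ be fusion categories.
\begin{enumerate}
\item[(a)] (Ocneanu rigidity) Up to isomorphism, there are finitely many tensor functors $\calA \to \calA'$.
\item[(b)] Every object of $\calA$ is isomorphic to its double dual. If $\calA$ is pivotal, the dimensions of simple objects are nonzero; if $\calA$ is spherical, they are also real.
\item[(c)] The centers $\calZ(\calA)$ and $\calZ(\calA')$ are braided equivalent if and only if $\calA$ and $\calA'$ are Morita equivalent.
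\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b), see \cite[\S 2]{eno}. For (c), see \cite[Theorem~8.12.3]{egno}.
\end{proof}

\begin{remark} \label{R:gauge}
A tensor structure on the identity functor of $\calA$ amounts to a family of automorphisms of the spaces $V_{ab}^c$ which commutes with the associators
\[
\bigoplus_e V_{ab}^e \otimes V_{ec}^d \longrightarrow \bigoplus_f V_{bc}^f \otimes V_{af}^d.
\]
Two families give isomorphic tensor functors if and only if they differ by a \emph{coboundary}, meaning a family of scalars $\eta_a \eta_b \eta_c^{-1}$ with all $\eta_a \in \CC^\times$.
\end{remark}

\subsection{Link invariants and surgery}

\begin{defn}
Let $\calC$ be a modular category with set of simple objects $I$. Put $D := \sum_{a \in I} d_a^2$, and let $\Omega := \sum_{a \in I} d_a a$ be the Kirby color. For a link $L$ whose components are colored by elements of $I$ or by $\Omega$, let $J(L)$ be its Reshetikhin--Turaev evaluation. Thus the unknot colored by $a$ has value $d_a$, and the values of the Hopf link form the invertible matrix $(S_{ab})$.

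Let $\tilde{J}(L)$ be the result of dividing $J(L)$ by one factor $d_a$ for each component colored by an element $a \in I$.
\end{defn}

\begin{lemma} \label{L:modular}
Let $\calC$ be a modular category.
\begin{enumerate}
\item[(a)] Encircling strands colored by an object $X$ with a $0$-framed unknot colored by $\Omega$ gives $D$ times the projector of $X$ onto its $\one$-isotypic part.
\item[(b)] We have $\dim \Hom(\one, a \otimes b \otimes c) = D^{-1} \sum_{x \in I} S_{ax} S_{bx} S_{cx}/d_x$.
\item[(c)] The universal grading group of $\calC$ is dual to its group of invertible objects.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b), see \cite[\S 3.1]{bakalov-kirillov}. For (c), see \cite[Theorem~6.3]{gelaki-nikshych}.
\end{proof}

\begin{theorem}[M\"uger, Turaev--Virelizier] \label{T:surgery}
Let $\calA$ be a spherical fusion category of global dimension $\Delta$. Then $\calZ(\calA)$ is modular with $D = \Delta^2$, and its Reshetikhin--Turaev TQFT is isomorphic to the Turaev--Viro TQFT of $\calA$. In particular, if $M$ is obtained by surgery on a link $L$ with $n$ components, then
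\[
\TV_\calA(M) = \Delta^{-n-1} J(L),
\]
where every component of $L$ is colored by $\Omega$.
\end{theorem}
\begin{proof}
See \cite{muger} and \cite[Chapter~17]{turaev-virelizier}.
\end{proof}

\section{Closed manifolds and the center}
\label{sec:closed}

We now recover the center of a spherical fusion category from the invariants of closed manifolds. When two categories are in play, primes indicate quantities attached to the second.

\subsection{From closed manifolds to colored links}

\begin{lemma} \label{L:band}
In a link colored by objects of a modular category, choose two arcs with the same color $a \in I$. Attach a band between them, compatibly with orientations and framings, and encircle the band with a $0$-framed unknot colored by $\Omega$. This multiplies $\tilde{J}$ by $D$ if the arcs lie on different components, and by $D/d_a^2$ otherwise.
\end{lemma}
\begin{proof}
The projector of $a \otimes a^*$ onto $\one$ is $d_a^{-1}$ times a cap followed by a cup. By Lemma~\ref{L:modular}(a), the operation therefore multiplies $J$ by $D/d_a$. The number of components colored by $a$ drops by one in the first case, and rises by one in the second.
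\end{proof}

The next argument is modeled on the interpolation used by Lov\'asz \cite{lovasz} to recover a weighted graph from its homomorphism numbers.

\begin{prop} \label{P:links}
Let $\calA, \calA'$ be spherical fusion categories such that $\TV_\calA(M) = \TV_{\calA'}(M)$ for all $M$. Suppose that $\calZ(\calA)$ has an odd number of invertible objects. Then there is a bijection $\pi\colon I \to I'$ between the simple objects of $\calZ(\calA)$ and $\calZ(\calA')$ which preserves the unit, the fusion rules, and the values of all colored links.
\end{prop}
\begin{proof}
Taking $M = S^3$ in Theorem~\ref{T:surgery} gives $\Delta = \Delta'$, and so $D = D'$.

Put $r := \# I$. By a \emph{marked link}, we mean a link with an ordered list of $r$ distinguished components, all other components being colored by $\Omega$. Such a link $L$ defines a function $f_L$ on the finite set $I^r \sqcup (I')^r$: color the distinguished components by the given tuple and evaluate $\tilde{J}$ or $\tilde{J}'$. Let $R$ be the linear span of the $f_L$.

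The marked unlink gives the constant function $1$. Given marked links $L_1, L_2$, take their split union and join corresponding distinguished components as in Lemma~\ref{L:band}. The result is a marked link with function $D^r f_{L_1} f_{L_2}$. Hence $R$ is a unital algebra of functions on a finite set, and so is spanned by the indicator functions of the blocks of a partition of that set.

Give each tuple the weight $w$ equal to the product of the squares of the dimensions of its entries; this is positive by Lemma~\ref{L:standard}(b). The sum of $w f_L$ over $I^r$ is the value of $L$ with every component colored by $\Omega$. By Theorem~\ref{T:surgery} and our hypothesis, it equals the sum of $w f_L$ over $(I')^r$. Applying this to indicator functions, we see that every block which meets $I^r$ also meets $(I')^r$.

Consider a tuple listing all elements of $I$, and choose a tuple of $(I')^r$ in the same block. This defines a map $\pi\colon I \to I'$. For any link $L$ colored by elements of $I$ and by $\Omega$, we claim that
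\begin{equation} \label{eq:normalized}
\tilde{J}'(\pi L) = \tilde{J}(L),
\end{equation}
where $\pi L$ is obtained by replacing each color $a$ by $\pi(a)$ and $\Omega$ by $\Omega'$. Indeed, we may use Lemma~\ref{L:band} to merge components of the same simple color, and add a split unknot for each missing color. This multiplies both sides by the same power of $D$ and reduces to the case of a marked link.

Put $s_a := d'_{\pi(a)}/d_a$. For the Hopf link, \eqref{eq:normalized} reads
\[
S'_{\pi(a)\pi(b)} = s_a s_b S_{ab}.
\]
Since $S$ is invertible, $\pi$ is injective. Nothing so far has used the hypothesis on invertible objects, so by symmetry $\# I = \# I'$ and $\pi$ is bijective. The unit is the only $a$ with $S_{ab} = d_a d_b$ for all $b$, so $\pi(\one) = \one$. Applying \eqref{eq:normalized} to an unknot modified as in Lemma~\ref{L:band} gives $s_a^2 = 1$.

By Lemma~\ref{L:modular}(b), applying $\pi$ multiplies $\dim \Hom(\one, a \otimes b \otimes c)$ by $s_a s_b s_c$. As dimensions of vector spaces are nonnegative, $\pi$ preserves the fusion rules and $a \mapsto s_a$ is a grading of $\calZ(\calA)$ by $\{\pm 1\}$. This grading is trivial by Lemma~\ref{L:modular}(c). Hence \eqref{eq:normalized} also holds for the unnormalized invariants.
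\end{proof}

\subsection{From colored links to gauge orbits}

We next combine two known devices. One is the expression of contracted $6j$-symbols as link invariants, as in the chain-mail links of Roberts \cite{roberts} and the fundamental shadow links of Costantino--Thurston \cite{costantino-thurston}. The other is the use of invariant theory to separate gauge orbits, as in Hagge--Titsworth \cite{hagge-titsworth}.

\begin{prop} \label{P:orbits}
Let $\calC, \calC'$ be modular categories with the same set $I$ of simple objects, the same fusion rules, and the same values on all colored links. Then $\calC$ and $\calC'$ are braided equivalent.
\end{prop}
\begin{proof}
Choose identifications of the spaces $V_{ab}^c$ for $\calC$ with those for $\calC'$, and put $\Gamma := \prod_{a,b,c} \GL(V_{ab}^c)$. Let $\calX$ be the affine variety of tuples $(F, F^{-1}, R, R^{-1})$, where $F$ is a family of associators as in Remark~\ref{R:gauge} and $R$ is a family of isomorphisms $V_{ab}^c \to V_{ba}^c$, subject to the pentagon and hexagon equations. This is a closed $\Gamma$-stable subvariety of a direct sum of mixed tensor spaces. Each point defines a semisimple braided monoidal category; the unit axiom of \cite[Definition~2.1.1]{egno} follows from the fusion rules. Points in one orbit define equivalent categories. Let $x, x'$ be the points given by $\calC, \calC'$.

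We first show that every $\Gamma$-invariant polynomial takes the same value at $x$ and $x'$. By the first fundamental theorem of invariant theory, it suffices to treat a complete contraction of a tensor product of blocks of $F^{\pm 1}$ and $R^{\pm 1}$. In either category, identify the dual of $V_{ab}^c$ with $\Hom(a \otimes b, c)$ via composition. After multiplication by the dimension of a simple object, each matrix coefficient of $F^{\pm 1}$ or $R^{\pm 1}$ is the value of a closed ribbon graph, namely a tetrahedron or a theta graph with one crossing. The contraction is then computed from the split union of these graphs. The coupons are matched in pairs, and for each pair we sum over dual bases $v_\mu \in V_{ab}^c$ and $v^\mu \in \Hom(a \otimes b, c)$.

Bend the legs colored by $c$, so that the coupons of one pair become morphisms
\[
\tilde{v}_\mu\colon \one \to a \otimes b \otimes c^*, \qquad
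\tilde{v}^\mu\colon a \otimes b \otimes c^* \to \one, \qquad
\tilde{v}^\mu \tilde{v}_\nu = d_c \delta_{\mu\nu}.
\]
By an isotopy, place the first directly above the second. The sum $\sum_\mu \tilde{v}_\mu \tilde{v}^\mu$ is $d_c$ times the projector onto the $\one$-isotypic part. By Lemma~\ref{L:modular}(a), we may replace it with $d_c/D$ times three parallel strands encircled by $\Omega$. Doing this for every pair, with the same isotopies for $\calC$ and $\calC'$, we express the contraction in terms of dimensions and values of colored links. These agree for $\calC$ and $\calC'$.

Hence $x$ and $x'$ lie in one fiber $\calY$ of the quotient map $\calX \to \calX/\!/\Gamma$. We claim that every $y \in \calY$ defines a rigid category. For $a \in I$, compose the block
\[
V_{aa^*}^{\one} \otimes V_{\one a}^a \longrightarrow V_{a^*a}^{\one} \otimes V_{a\one}^a
\]
of $F$ with the opposite block of $F^{-1}$. The result is an invariant scalar function which is nonzero at $x$, and hence at $y$. In the category defined by $y$, we can thus scale morphisms $\one \to a \otimes a^*$ and $a^* \otimes a \to \one$ so that the zigzag composition on $a$ is the identity. The zigzag composition on $a^*$ is then a nonzero idempotent, and hence also the identity. This proves the claim.

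By Lemma~\ref{L:standard}(a) and Remark~\ref{R:gauge}, the stabilizer of any $y \in \calY$ contains the group of coboundaries with finite index. Thus all orbits in $\calY$ have the same dimension, and so all are closed. Since $\Gamma$ is reductive, $\calY$ contains only one closed orbit. Hence $x$ and $x'$ lie in the same orbit.
\end{proof}

\begin{cor} \label{C:closed to Morita}
Under the hypotheses of Proposition~\ref{P:links}, the categories $\calA$ and $\calA'$ are Morita equivalent.
\end{cor}
\begin{proof}
Combine Proposition~\ref{P:links}, Proposition~\ref{P:orbits}, and Lemma~\ref{L:standard}(c).
\end{proof}

\section{Near-group categories}
\label{sec:near-group}

In the unitary case, equivalences and centers of near-group categories are analyzed in \cite{izumi, evans-gannon}. The categories we use are not unitary, so we prove what we need directly, from two features of Izumi's formulas.

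\subsection{Frames}

\begin{hypothesis} \label{H:p}
For the remainder of the paper, let $p > 3$ be a prime with $p \equiv 3 \pmod{4}$.
\end{hypothesis}

\begin{defn}
A \emph{near-group category of type $p$} is a fusion category whose simple objects consist of a group $G$ of $p$ invertible objects and one further object $\rho$, with
\[
g \otimes \rho \cong \rho \cong \rho \otimes g \quad (g \in G), \qquad
\rho \otimes \rho \cong \rho^{\oplus p} \oplus \bigoplus_{g \in G} g.
\]
For $g \in G$, choose an isomorphism $t_g \colon g \otimes \rho \to \rho$ and define an operator on $V_{\rho\rho}^\rho$ by
\[
\alpha_g(T) := (t_g \otimes \id_\rho) \circ (\id_g \otimes T) \circ t_g^{-1}.
\]
(Here and below we suppress associators.) This does not depend on the choice of $t_g$.
\end{defn}

\begin{defn} \label{D:frame}
A \emph{frame} of such a category consists of a basis $(T_i)_{i \in \FF_p}$ of $V_{\rho\rho}^\rho$ and a function $\beta\colon \FF_p \to \Qbar^\times$ satisfying the following conditions. Write $T'_i \colon \rho \otimes \rho \to \rho$ for the dual basis.
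\begin{enumerate}
\item[(i)] For some isomorphism $i \mapsto \theta_i$ from $\FF_p$ to the character group of $G$, we have $\alpha_g(T_i) = \theta_i(g) T_i$ for all $g$ and $i$.
\item[(ii)] The scalar
\[
\Theta(i,j;k,l) := T'_i \circ (T'_j \otimes \id_\rho) \circ (\id_\rho \otimes T_k) \circ T_l
\]
is a root of unity times $\beta(k-i)$ if $i+j = l$, and is zero otherwise.
\end{enumerate}
We say that the category is \emph{framed} if it admits a frame.
\end{defn}

\begin{defn}
Put $W := \Qbar \otimes_\ZZ \Qbar^\times$, with $\Aut(\CC)$ acting on the second factor only. For $x \in \Qbar^\times$, put $[x] := 1 \otimes x$; this vanishes if $x$ is a root of unity. Given a frame of $\calA$, put
\[
u(\calA) := \sum_{k \in \FF_p^\times} \left( \frac{k}{p} \right) [\beta(k)] \in W.
\]
\end{defn}

\begin{lemma} \label{L:u}
Up to sign, $u(\calA)$ depends only on the tensor equivalence class of the framed category $\calA$. For $\sigma \in \Aut(\CC)$, the category $\calA^\sigma$ is framed and $u(\calA^\sigma) = \pm \sigma(u(\calA))$.
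\end{lemma}
\begin{proof}
An equivalence carries frames to frames, so it suffices to compare two frames of $\calA$. By (i), the second basis has the form $(\lambda_i T_{ti})_i$ for some $t \in \FF_p^\times$ and $\lambda_i \in \CC^\times$. The scalar $\Theta(i,0;0,i)$ is unaffected by rescaling the basis, and by (ii) its class in $W$ is $[\beta(-i)]$. Changing the frame thus replaces $[\beta(k)]$ by $[\beta(tk)]$, which multiplies $u(\calA)$ by $\left(\frac{t}{p}\right)$. For the second assertion, apply $\sigma$ to a frame.
\end{proof}

\subsection{Autoequivalences}

\begin{lemma} \label{L:auto}
Let $\calA$ be a framed near-group category of type $p$. Any tensor autoequivalence of $\calA$ which fixes the class of each simple object is isomorphic to the identity.
\end{lemma}
\begin{proof}
Such an autoequivalence is given by a family $\Phi$ of automorphisms as in Remark~\ref{R:gauge}. On $V_{\rho\rho}^\rho$ it commutes with the $\alpha_g$, so $\Phi(T_i) = \lambda_i T_i$ for some scalars $\lambda_i$. By Definition~\ref{D:frame}(ii), we have $\lambda_k \lambda_{i+j} = \lambda_i \lambda_j$ for all $i,j,k$, so $\lambda_k$ is independent of $k$. By choosing $\eta_\rho$ and the $\eta_g$ suitably, we may modify $\Phi$ by a coboundary so that it is trivial on $V_{\rho\rho}^\rho$ and on every $V_{g\rho}^\rho$.

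The remaining nonzero spaces are one-dimensional. The associators
\begin{align*}
V_{g,h}^{gh} \otimes V_{gh,\rho}^\rho &\cong V_{h\rho}^\rho \otimes V_{g\rho}^\rho, \\
V_{\rho g}^\rho \otimes V_{\rho\rho}^\rho &\cong V_{g\rho}^\rho \otimes V_{\rho\rho}^\rho, \\
V_{g\rho}^\rho \otimes V_{\rho\rho}^g &\cong V_{\rho\rho}^{\one} \otimes V_{g,\one}^g
\end{align*}
show in turn that $\Phi$ is trivial on $V_{g,h}^{gh}$, is trivial on $V_{\rho g}^\rho$, and acts on $V_{\rho\rho}^g$ by a scalar $s$ independent of $g$. Finally, the associator of $\rho,\rho,\rho$ has a block $V_{\rho\rho}^{\one} \otimes V_{\one\rho}^\rho \to V_{\rho\rho}^\rho \otimes V_{\rho\rho}^\rho$. This block expresses the Frobenius reciprocity isomorphism $\Hom(\rho \otimes \rho, \rho) \cong \Hom(\rho, \rho \otimes \rho)$, and so is nonzero. Hence $s = 1$.
\end{proof}

\begin{cor} \label{C:spherical}
Let $\calA$ be a framed near-group category of type $p$.
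\begin{enumerate}
\item[(a)] The category $\calA$ admits a spherical structure, and its global dimension generates the field $\QQ(\sqrt{p(p+4)})$.
\item[(b)] The forgetful functor $\calZ(\calA) \to \calA$ restricts to an equivalence between the maximal pointed subcategories. In particular, $\calZ(\calA)$ has exactly $p$ invertible objects.
\end{enumerate}
\end{cor}
\begin{proof}
By Lemma~\ref{L:standard}(b), we may apply Lemma~\ref{L:auto} to the double dual functor to obtain a pivotal structure. From $d_g d_\rho = d_\rho \neq 0$ we get $d_g = 1$ for $g \in G$. Since $\rho$ is self-dual, the pivotal structure is spherical. We have $d_\rho^2 = p d_\rho + p$, and the global dimension is $p + d_\rho^2 = p(d_\rho + 2)$. This proves (a).

Applying Lemma~\ref{L:auto} to conjugation by $g \in G$ shows that $g$ admits a half-braiding. Two half-braidings differ by a tensor automorphism of the identity functor. Any such automorphism is trivial because every simple object, including $\rho$, occurs in $\rho \otimes \rho$. This proves (b).
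\end{proof}

\subsection{Morita equivalences}

To control the Morita class, we list the possible fusion rules of module categories, in the manner of Grossman--Snyder \cite{grossman-snyder}.

\begin{lemma} \label{L:module}
Let $\calA$ be a near-group category of type $p$ and let $\calM$ be an indecomposable semisimple $\calA$-module category. Then $\calM$ has a simple object $m$ with $\Hom(\rho \otimes m, m) = 0$.
\end{lemma}
\begin{proof}
On the $G$-invariant part of $K_0(\calM) \otimes \QQ$, the class of $\rho$ satisfies the irreducible equation $x^2 - px - p = 0$; on the complementary part it acts by zero. The sum of all simple objects of $\calA$ acts by a matrix with positive entries, whose largest eigenvalue is simple by the Perron--Frobenius theorem. Hence the invariant part has dimension $2$. That is, $G$ has two orbits on the simple objects of $\calM$, of sizes $s_1, s_2 \in \{1,p\}$.

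Let $n_{ij}$ be the multiplicity of an object of the $j$-th orbit in the product of $\rho$ with an object of the $i$-th orbit. This does not depend on the objects chosen, and $n_{12} = n_{21}$ because $\rho$ is self-dual. On the two orbit sums, $\rho$ acts by the matrix $(s_i n_{ij})$, so
\[
s_1 n_{11} + s_2 n_{22} = p, \qquad s_1 s_2 (n_{11} n_{22} - n_{12}^2) = -p.
\]
The second equation excludes $s_1 = s_2 = p$. If $s_1 = s_2 = 1$, then $(n_{11} - n_{22})^2 + (2n_{12})^2 = p(p+4)$, which is impossible because the prime $p \equiv 3 \pmod 4$ divides the right side exactly once. We may thus assume $(s_1, s_2) = (p,1)$. The first equation then gives $(n_{11}, n_{22}) = (0,p)$ or $(1,0)$.
\end{proof}

\begin{prop} \label{P:Morita}
Let $\calA, \calA'$ be Morita equivalent near-group categories of type $p$, with $\calA$ framed. Then $\calA$ and $\calA'$ are tensor equivalent.
\end{prop}
\begin{proof}
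Let $\calM$ be a module category realizing the Morita equivalence. Choose $m$ as in Lemma~\ref{L:module} and let $A$ be its internal endomorphism algebra. Then $\calA'$ is equivalent to the category of $A$-bimodules in $\calA$ \cite[\S 7.10, \S 7.12]{egno}.

By the choice of $m$, the object $A$ does not contain $\rho$. By Corollary~\ref{C:spherical}(b), $A$ lifts to an algebra in $\calZ(\calA)$. Using the half-braiding to define the left action, we obtain a tensor functor $X \mapsto X \otimes A$ from $\calA$ to the category of $A$-bimodules, and hence a tensor functor $\calA \to \calA'$.

This functor preserves Frobenius--Perron dimensions. As that of $\rho$ is irrational, $\rho$ must map to the noninvertible simple object of $\calA'$. By comparing the decompositions of $\rho \otimes \rho$, we see that the functor is bijective on simple objects, and hence is an equivalence.
\end{proof}

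\section{Class invariants of real quadratic fields}
\label{sec:class fields}

\subsection{Setup}

\begin{hypothesis} \label{H:K}
For the remainder of the paper, assume also that $p+4$ is squarefree. Put
\[
K := \QQ(\sqrt{p(p+4)}) \subset \RR, \qquad \eps := \frac{p+2+\sqrt{p(p+4)}}{2}.
\]
Let $\infty_1$ be the given real place of $K$ and $\infty_2$ the other one. Let $\Cl(K)$ be the class group, $h$ its order, and $H$ the Hilbert class field. We identify ray class characters with characters of $\Gal(\Qbar/K)$ by class field theory.
\end{hypothesis}

\begin{remark} \label{R:units}
We have $\calO_K = \ZZ[\eps]$ and $(\eps-1)^2 = p\eps$. No unit has norm $-1$, because $p \equiv 3 \pmod 4$ is ramified. As the coefficient of the square root in $\eps$ is as small as possible, the totally positive unit $\eps$ is fundamental. The element $\eps - 1$ has norm $-p$ and generates the prime $\frakp$ above $p$.
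\end{remark}

\begin{defn} \label{D:classes}
Let $\Cl^+(\frakp)$ be the ray class group modulo $\frakp \infty_1 \infty_2$. By Remark~\ref{R:units}, recording the residue and the signs of a generator identifies the kernel of $\Cl^+(\frakp) \to \Cl(K)$ with
\[
(\FF_p^\times \times \{\pm\} \times \{\pm\})/\langle (-1,-,-) \rangle.
\]
Put $\frakr_1 := (1,-,+)$, $\frakr_2 := (1,+,-)$, and $\frakC_k := (k,+,-)$ for $k \in \FF_p^\times$. The kernel then consists of the $2(p-1)$ classes $\frakC_k$ and $\frakC_k \frakr_1$.

For $\frakC \in \Cl^+(\frakp)$, let $\zeta(s, \frakC)$ be the partial zeta function, and define the \emph{Shintani invariant} $X(\frakC) > 0$ by
\begin{equation} \label{eq:Shintani}
2\log X(\frakC) = -\zeta'(0,\frakC) - \zeta'(0,\frakC\frakr_1) + \zeta'(0,\frakC\frakr_2) + \zeta'(0,\frakC\frakr_1\frakr_2).
\end{equation}
\end{defn}

\subsection{The categories of Radchenko and Wheeler}

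\begin{theorem}[Radchenko--Wheeler] \label{T:RW}
The numbers $X(\frakC_k)$ are algebraic. Moreover, there exists a near-group category $\calA_p$ of type $p$ admitting a frame with
\[
\beta(0) = \sqrt{\eps/p}, \qquad \beta(k) = X(\frakC_k)/\sqrt{p} \quad (k \in \FF_p^\times).
\]
\end{theorem}
\begin{proof}
We explain how to read this off from \cite{rw}. Take $\gamma := \left(\begin{smallmatrix} p+2 & -1 \\ 1 & 0 \end{smallmatrix}\right)$, with fixed point $\eps$. By \cite[Theorems~1 and~2]{rw}, the function $E := F_\gamma^+$ defined there takes algebraic values, has $E(0) = \sqrt{\eps}$, and is a finite quantum dilogarithm on a group of order $p$. This group is $\frakp^{-1}/\calO_K$. We identify it with $\FF_p$ using the totally positive representatives
\[
z_k := 1 + k(\eps-1)/p \qquad (k = 1,\dots,p-1).
\]
The ideal $z_k \frakp$ is generated by $(k+1)\eps - 1$, and so has class $\frakC_k$. By the formula of Shintani and Yamamoto \cite{yamamoto} recalled in \cite[\S 2.3]{rw} (where $X$ is denoted $X_1$), $X(\frakC_k)$ is the value $\calS(z_k;\eps)$ of the double sine function. By the comparison between $\calS$ and Faddeev's function given in the same place, $X(\frakC_k)/E(k)$ is a root of unity times
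\[
\exp\left( \frac{\pi i}{2\eps} \left( z_k^2 - (\eps+1) z_k + \frac{1 + 3\eps + \eps^2}{6} \right) \right)
= \exp\left( \frac{\pi i}{2} \left( \frac{p-1}{6} - \frac{k(p-k)}{p} \right) \right).
\]
Hence $E(k)$ is a root of unity times $X(\frakC_k)$; compare \cite[Theorem~1.1]{kopp}.

In \cite[\S 5]{rw}, it is shown by the method of \cite{evans-gannon2} that Izumi's construction \cite[\S 5]{izumi} yields a fusion category from any finite quantum dilogarithm, with no unitarity assumption. In Izumi's notation, the input consists of a nondegenerate bicharacter $\langle \cdot, \cdot \rangle$, a function $a$ valued in roots of unity, and the function $b = E/\sqrt{p}$. The objects are endomorphisms of an algebra generated by elements $S_g, T_g$ and their duals $S'_g, T'_g$. The $T_g$ form a basis of $V_{\rho\rho}^\rho$, the morphism $\id_\rho \otimes T_k$ is the element $\rho(T_k)$, and
\[
\alpha_g(T_i) = \langle g, i \rangle T_i, \qquad
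\rho(T_k) = \sum_{j,l} a(j)\, b(j+k) \langle l, k \rangle\, T_{j+l} T_{-j} T'_l + \cdots.
\]
Each omitted term begins with some $S_g$ or ends with some $S'_g$, and so does not contribute to $\Theta$. These two formulas give conditions (i) and (ii) of Definition~\ref{D:frame}.
\end{proof}

\begin{remark}
Other conventions for Izumi's equations replace $E(k)$ by a root of unity times $E(\pm k)$. This changes $u(\calA_p)$ at most by a sign, and so has no effect on what follows.
\end{remark}

\subsection{The Galois action}

\begin{defn}
Let $\iota$ denote complex conjugation. Let $\lambda\colon W \to \CC$ be the $\Qbar$-linear map with $\lambda([x]) = \log|x|$; note that $\lambda \circ \iota = \lambda$.
\end{defn}

\begin{lemma}[Baker] \label{L:Baker}
The map $\lambda$ is injective on the fixed subspace $W^\iota$.
\end{lemma}
\begin{proof}
Since $[x] + \iota[x] = [|x|^2]$, the space $W^\iota$ has a basis consisting of classes of multiplicatively independent positive real algebraic numbers. Their logarithms are linearly independent over $\Qbar$ by \cite[Theorem~2.1]{baker}.
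\end{proof}

\begin{theorem}[Stark] \label{T:Stark}
Let $F$ be an imaginary quadratic field and let $\xi$ be a nontrivial continuous character of $\Gal(\Qbar/F)$. Then there exists $w \in W$ such that $\lambda(w) = L'(0,\xi)$ and $\sigma(w) = \xi(\sigma)^{-1} w$ for all $\sigma \in \Gal(\Qbar/F)$.
\end{theorem}
\begin{proof}
This follows from the Kronecker limit formulas and the reciprocity law for elliptic units. See \cite{stark} or \cite[Chapter~IV, \S 3]{tate}.
\end{proof}

\begin{defn} \label{D:chi}
Let $\chi_0$ be the quadratic character of $K(\sqrt{\eps-1})/K$. Since $\eps^2 = (p+2)\eps - 1 \equiv \eps - 1 \pmod 4$, this extension is unramified above $2$, so its conductor is $\frakp\infty_2$. Hence
\[
\chi_0(\frakr_1) = 1, \qquad \chi_0(\frakr_2) = -1, \qquad \chi_0(\frakC_k) = -\left(\frac{k}{p}\right).
\]
Let $\Xi$ be the set of the $h$ characters $\chi_0 \phi$, where $\phi$ is a character of $\Cl(K)$. All of these have conductor $\frakp \infty_2$.
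\end{defn}

\begin{lemma} \label{L:eigenvector}
Suppose that $\Cl(K)$ is killed by $4$. For each $\chi \in \Xi$, there exists a nonzero $w_\chi \in W^\iota$ such that $\lambda(w_\chi) = L'(0,\chi)$ and $\sigma(w_\chi) = \chi(\sigma)^{-1} w_\chi$ for all $\sigma \in \Gal(\Qbar/K)$.
\end{lemma}
\begin{proof}
Write $\chi = \chi_0 \phi$ and let $\chi^\tau$ be its conjugate under the nontrivial automorphism of $K$. Then $\chi(\iota) = 1$ and $\chi^\tau(\iota) = -1$, so $U := \Ind_K^\QQ \chi$ is irreducible. Since $\phi^\tau = \phi^{-1}$ and $\phi^4 = 1$, the character $\chi/\chi^\tau = \chi_0 \chi_0^\tau \phi^2$ has order $2$. The projective image of $U$ therefore has order $4$, and it is not cyclic because $U$ is irreducible.

The image of $\iota$ in this group is nontrivial, so some subgroup of index $2$ does not contain it. This subgroup cuts out an imaginary quadratic field $F$ over which $U$ has cyclic projective image, and hence becomes reducible. Consequently $U \cong \Ind_F^\QQ \xi$ for some nontrivial character $\xi$, and $L(s,\chi) = L(s,\xi)$.

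Choose $w$ as in Theorem~\ref{T:Stark} and put $w_\chi := (w + \iota w)/2$, so that $\lambda(w_\chi) = L'(0,\chi)$. This is nonzero: as $\chi$ is nontrivial and is unramified at exactly one real place, $L(s,\chi)$ has a simple zero at $s=0$. The Galois conjugates of $w$ span a copy of the dual of $U$, on which $\Gal(\Qbar/K)$ acts through $\chi^{-1} \oplus (\chi^\tau)^{-1}$. The vector $w_\chi$ lies in this copy and is fixed by $\iota$, so it lies in the first summand.
\end{proof}

\begin{prop} \label{P:Galois}
Suppose that $\Cl(K)$ is killed by $4$. If $\sigma \in \Gal(\Qbar/K)$ satisfies $\sigma(u(\calA_p)) = \pm u(\calA_p)$, then $\sigma$ is trivial on $H$.
\end{prop}
\begin{proof}
Since the Legendre symbol sums to zero, Theorem~\ref{T:RW} gives
\[
u := u(\calA_p) = \sum_{k \in \FF_p^\times} \left(\frac{k}{p}\right) [X(\frakC_k)] \in W^\iota.
\]
Each $\chi \in \Xi$ is ramified at $\frakp$, so $L(s,\chi) = \sum_\frakC \chi(\frakC) \zeta(s,\frakC)$. By \eqref{eq:Shintani},
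\[
\sum_{\frakC \in \Cl^+(\frakp)} \chi(\frakC) \log X(\frakC) = -2L'(0,\chi).
\]
Now sum over $\chi \in \Xi$. On the left, only the classes $\frakC_k$ and $\frakC_k \frakr_1$ survive, and these two make equal contributions. By Definition~\ref{D:chi}, the left side becomes $-2h\lambda(u)$. Using Lemma~\ref{L:eigenvector} and Lemma~\ref{L:Baker}, we conclude that
\[
h u = \sum_{\chi \in \Xi} w_\chi.
\]
The $w_\chi$ are nonzero eigenvectors for distinct characters of $\Gal(\Qbar/K)$, so they are linearly independent. If $\sigma(u) = \pm u$, then all $\chi \in \Xi$ take the same value on $\sigma$. Hence every character of $\Cl(K)$ is trivial on $\sigma$.
\end{proof}

\subsection{A class group of order four}

\begin{lemma} \label{L:107}
For $p = 107$, the class group of $K = \QQ(\sqrt{11877})$ is cyclic of order $4$. Consequently, $H$ is a nonabelian Galois extension of $\QQ$ of degree $8$.
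\end{lemma}
\begin{proof}
Here $p+4 = 3 \cdot 37$, and the Minkowski bound is less than $55$. Among the primes below this bound, $3$ and $37$ ramify, while $23, 29, 31, 43$ split. The others are inert: we have $11877 \equiv 5 \pmod 8$, and modulo $5, 7, 11, 13, 17, 19, 41, 47, 53$ the number $11877$ reduces to the nonresidues $2, 5, 8, 8, 11, 2, 28, 33, 5$.

The norm of $\eps - n$ is $n^2 - 109n + 1$, which takes the following values.
\[
\begin{array}{c|ccccc}
n & -1 & 7 & 9 & 10 & 38 \\
\hline
\text{norm} & 3 \cdot 37 & -23 \cdot 31 & -29 \cdot 31 & -23 \cdot 43 & -3 \cdot 29 \cdot 31
\end{array}
\]
Write $(\eps - 9) = \frakq_{29} \frakq_{31}$, and let $\frakq_3$ be the prime above $3$. By the first four columns, $\Cl(K)$ is generated by $\frakq_3$ and $\frakq_{29}$. Since $38$ is congruent to $9$ modulo $29$ but not modulo $31$, we have $(\eps - 38) = \frakq_3 \frakq_{29} \overline{\frakq}_{31}$. Hence $\frakq_3 \frakq_{29}^2$ is principal.

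It remains to check that $\frakq_3$ is not principal. If $\frakq_3 = (x)$, then $x^2/3$ is a positive unit, so one of $3$ and $3\eps$ is a square in $K$. Since $107\eps = (\eps-1)^2$, one of $3$ and $321$ would be a square in $K$, which is false.

The last assertion holds because $\Gal(K/\QQ)$ acts on $\Gal(H/K) \cong \Cl(K)$ by inversion.
\end{proof}

\section{Fields of invariants and corollaries}
\label{sec:corollaries}

\subsection{Proof of the main theorems}

We retain Hypotheses~\ref{H:p} and~\ref{H:K}, and equip the category $\calA_p$ of Theorem~\ref{T:RW} with a spherical structure using Corollary~\ref{C:spherical}(a).

\begin{theorem} \label{T:main}
Suppose that $\Cl(K)$ is killed by $4$, and let $\sigma \in \Aut(\CC)$. Then each of the following statements implies the next.
\begin{enumerate}
\item[(a)] For every $3$-manifold $M$, the number $\TV_{\calA_p}(M)$ is fixed by $\sigma$.
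\item[(b)] The categories $\calA_p^\sigma$ and $\calA_p$ are Morita equivalent.
\item[(c)] The categories $\calA_p^\sigma$ and $\calA_p$ are tensor equivalent.
\item[(d)] The automorphism $\sigma$ is trivial on $H$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Corollary~\ref{C:spherical}(b), we may apply Corollary~\ref{C:closed to Morita} to see that (a) implies (b). By Proposition~\ref{P:Morita}, (b) implies (c). If (c) holds, then $\sigma$ fixes the global dimension of $\calA_p$, and so is trivial on $K$ by Corollary~\ref{C:spherical}(a). By Lemma~\ref{L:u}, we also have $\sigma(u(\calA_p)) = \pm u(\calA_p)$. Proposition~\ref{P:Galois} then yields (d).
\end{proof}

To obtain hyperbolic examples, we use the familiar periodicity of quantum invariants under Dehn surgery (compare \cite{lackenby}).

\begin{lemma} \label{L:hyperbolic}
For any spherical fusion category $\calA$ and any $3$-manifold $M$, there exists a hyperbolic $3$-manifold $M'$ with $\TV_\calA(M') = \TV_\calA(M)$.
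\end{lemma}
\begin{proof}
By Theorem~\ref{T:surgery} and Vafa's theorem \cite[\S 8.18]{egno}, there is a positive integer $n$ such that the $n$-th power of any Dehn twist acts trivially on the state space of the torus. By \cite{myers}, $M$ contains a knot with hyperbolic complement. Remove a tubular neighborhood of this knot and reglue it using the $nj$-th power of the Dehn twist along a longitude. This does not change the invariant, and for large $j$ the result is hyperbolic by Thurston's Dehn surgery theorem \cite[Theorem~5.8.2]{thurston}.
\end{proof}

\begin{cor} \label{C:main}
Theorem~\ref{T:invariants} and Theorem~\ref{T:forms} hold with $\calA = \calA_{107}$.
\end{cor}
\begin{proof}
By Lemma~\ref{L:107}, Theorem~\ref{T:main} applies and $H$ is nonabelian over $\QQ$. Recall that every subfield $k$ of $\CC$ is the fixed field of $\Aut(\CC/k)$.

Let $k$ be the field generated by the numbers $\TV_\calA(M)$. Every $\sigma \in \Aut(\CC/k)$ satisfies (a) of Theorem~\ref{T:main}, so $H \subseteq k$. Hence some $\TV_\calA(M)$ lies in no abelian extension of $\QQ$, and by Lemma~\ref{L:hyperbolic} we may take $M$ to be hyperbolic. This proves Theorem~\ref{T:invariants}.

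Now let $k$ be as in Theorem~\ref{T:forms}. By Definition~\ref{D:form} and Lemma~\ref{L:standard}(c), every $\sigma \in \Aut(\CC/k)$ satisfies (b) of Theorem~\ref{T:main}. Hence again $H \subseteq k$.
\end{proof}

\subsection{Complements}

\begin{remark}
Since $H$ is Galois over $\QQ$, both theorems also hold for every conjugate of $\calA_{107}$. In particular, they hold for a category in which all dimensions are positive.
\end{remark}

\begin{remark}
Choose $\sigma \in \Aut(\CC)$ which fixes all roots of unity and is nontrivial on $H$. The modular categories $\calZ(\calA_{107})$ and $\calZ(\calA_{107})^\sigma$ then have identical modular data, but by Theorem~\ref{T:main} they are distinguished by a closed $3$-manifold. The first examples of inequivalent modular categories with the same modular data, due to Mignard and Schauenburg \cite{mignard-schauenburg}, are also Galois conjugate. However, those categories are defined over cyclotomic fields.
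\end{remark}

\begin{remark}
The hypothesis that $\Cl(K)$ is killed by $4$ is used only to prove Lemma~\ref{L:eigenvector}, whose conclusion is a case of Stark's conjecture. Theorem~\ref{T:main} therefore holds for every $p$ satisfying Hypotheses~\ref{H:p} and~\ref{H:K} for which that conjecture holds for the characters in $\Xi$.
\end{remark}

\end{document}
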